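# The dissipation scale of the randomly forced dispersionless nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the small-viscosity exponents of all Sobolev norms in Kuksin's model of turbulence, $u_t-\nu u_{xx}+i|u|^2u=\sqrt\nu\,\eta$, in dimension one. The stationary solution satisfies $\mathbb E\|u\|_m^2=\nu^{(1-m)/2+o(1)}$ for every $m\ge0$. Its space scale is therefore $\nu^{1/4}$, and its energy tends to zero.

## 1. The problem and the result

Consider, on $[0,\pi]$ with Dirichlet (odd periodic) boundary conditions,
$$du=(\nu u_{xx}-i|u|^2u)\,dt+\sqrt\nu\sum_{d\ge1}b_d\sin(dx)\,d\beta_d. \tag{1}$$
The real and imaginary parts of the $\beta_d$ are independent standard Brownian motions. The $b_d$ are real and nonzero, and $\sum d^{2m}b_d^2<\infty$ for all $m$. Let $\|\cdot\|_m$ be the homogeneous Sobolev norm. Equation (1) has a unique stationary measure, under which $\|u\|_\infty$ has all moments [2, 3].

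Kuksin proposed (1) as a model of turbulence [1]. The basic problem is to find the size of the Sobolev norms, and hence the space scale, as $\nu\to0$. The best bounds I know are the upper bound of Kuksin and the lower bound of Huang and Kuksin [3, Corollary 3], both valid in every dimension:
$$C^{-1}\nu^{1-2m\kappa}\le\mathbb E\|u\|_m^2\le C\nu^{-m}\qquad(\kappa<1/35,\ 3\le m\in\mathbb N).$$
They place the space scale between $\nu^{1/2}$ and $\nu^{1/35}$. For suprema in time of $C^m$ norms, [3] obtains $1/16$ in place of $1/35$. That paper also leaves open whether $\mathbb E\|u\|_0^2$ stays bounded below.

**Theorem 1.** For every real $m\ge0$ and every $\delta>0$, the stationary solution of (1) satisfies, for all small $\nu$,
$$\nu^{(1-m)/2+\delta}\le\mathbb E\|u\|_m^2\le\nu^{(1-m)/2-\delta}.$$
Moreover, $\mathbb E\|u\|_\infty^k\le\nu^{k/4-\delta}$ for each fixed $k$.

In particular, asymptotically all dissipation takes place at frequencies between $\nu^{-1/4+\delta}$ and $\nu^{-1/4-\delta}$. We do not treat higher dimensions or logarithmic corrections.

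**Idea of the proof.** Without viscosity, (1) is the dispersion-free optical fiber channel. Building on Mecozzi [5], Kramer [4] studied its two-sample statistics. Noise mixes with the signal to create intensity differences, and the nonlinearity turns these into phase differences. The spectrum therefore broadens for every input waveform, which limits the power that can remain in a fixed band.

We use this mechanism to limit the amplitude that can escape viscous damping. The infinitesimal phase and intensity differences obey system (6) below. Its term $\varsigma\,dZ$ is Kramer's signal–noise mixing. Its term $p\,dB$ is the feedback omitted by his jointly Wiener idealization.

A large amplitude would give a solution of (6) with bounded mean dissipation. We show that any visible pattern in this solution either grows too much or can be steered by the noise into blow-up (§5). The solution must then be almost flat (§6), and the flat state is unstable (§7).

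We also borrow the test function method [6] and the idea of generating nonlinear directions by fast controls [7].

## 2. Reduction to an amplitude bound

Put $\ell=\nu^{1/4}$ and $v(s,y)=\ell^{-1}u(\ell^{-2}s,\ell y)$. Here and below Brownian motions are rescaled without renaming. On $[0,\pi/\ell]$,
$$dv=(v_{yy}-i|v|^2v)\,ds+\sum b_d\sin(d\ell y)\,d\beta_d .$$
Let $\sigma(y)^2=\sum b_d^2\sin^2(d\ell y)$. Then $\sigma(y)\asymp\ell\operatorname{dist}(y)$, where dist is the distance to the boundary. For even $P$, Itô's formula and stationarity give
$$\mathcal E:=\mathbb E\int|v|^{P-2}|v_y|^2\le\frac P2\,\mathcal N,\qquad \mathcal N:=\mathbb E\int\sigma^2|v|^{P-2}, \tag{2}$$
with equality for $P=2$.

**Proposition 2.** For all $a\in(0,1)$ and even $P\ge4$, we have $\mathcal N=O(\ell^{-1-aP})$.

*Proof of Theorem 1.* We have $\mathbb E\|v\|_\infty^P\le C\ell^{-1}\mathcal E\le C\ell^{-2-aP}$. By Hölder's inequality, each moment of $\|v\|_\infty$ is at most $\ell^{-o(1)}$.

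Let $[\cdot]_k$ be the $L^k$ norm for probability times normalized length. Duhamel's formula over unit time and stationarity give
$$[\partial^{j+1}v]_k\le C\big(1+[\partial^jv]_k+[\partial^j(|v|^2v)]_k\big).$$
By induction, all these norms are at most $\ell^{-o(1)}$. Rescaling and interpolation give the upper bounds. Finally, $\mathbb E\|u\|_m^2$ is log-convex in $m$ and, by (2), equals a positive constant at $m=1$. So the upper bounds imply the lower bounds. ∎

For the rest of the paper, **suppose that $\ell^{1+aP}\mathcal N\to\infty$ along a sequence $\ell\to0$.** We derive a contradiction.

The set $\{|v|<\ell^{-a}\}$ contributes $o(\mathcal N)$ to $\mathcal N$. On $\{\ell|v|>K_1\sigma^2\}$ we have $\sigma^2|v|^{P-2}\le CK_1^{-2}|v|^P/\operatorname{dist}^2$. By Hardy's inequality and (2), this set contributes at most $\mathcal N/3$ if the constant $K_1$ is large. Hence
$$\mathcal G=\{(\omega,y_0):\ \ell^{-a}\le|v(0,y_0)|\le K_1\sigma(y_0)^2/\ell\}$$
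contributes at least $\mathcal N/2$.

From now on, probabilities refer to the measure $\mathbb Q$ on pairs $(\omega,y_0)$ with density proportional to $\sigma(y_0)^2|v(0,y_0)|^{P-2}1_{\mathcal G}$. This density is at most $\ell^{-C}$. It is known at time $0$, so the $\beta_d$ remain Brownian.

## 3. The local model

### 3.1 Normalization

Set $A=|v(0,y_0)|$, $\sigma_0=\sigma(y_0)$, $\lambda=(2A\sigma_0)^{2/3}$ and $\Lambda=2A^2/\lambda$. Then $\ell^{-a}\le\Lambda\le\ell^{-C}$. With $y=y_0+x/\sqrt\lambda$, the field $V(t,x)=v(t/\lambda,y)/A$ solves
$$dV=\big(V_{xx}-\tfrac i2\Lambda|V|^2V\big)dt+\Lambda^{-1}d\zeta,\qquad \zeta=\sum c_d(x)\beta_d,\quad c_d=\frac{b_d\sin(d\ell y)}{\sigma_0}.$$
Since $\ell/\sqrt\lambda=A\ell/(\sigma_0\Lambda)\le K_1\sigma_0/\Lambda$, the sequence $c=(c_d)$ satisfies $\|c(0)\|=1$, $\|c'\|\lesssim\Lambda^{-1}$ and $\|c''\|\lesssim\Lambda^{-2}$ in the Euclidean norm.

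We use the parameters
$$X=\ell^{-a/100},\qquad L=\log(1/\ell),\qquad D=\log L,\qquad T=\lceil L^2\rceil .$$
A quantity is *negligible* if it is $O(e^{-cD^{10}})$ for some constant $c>0$. Define
$$\varrho=|V|^2,\quad p=\Lambda\operatorname{Im}\frac{V_x}V,\quad r=-\tfrac12\Lambda^2\varrho_x,\quad S=(p,r),\quad \mu=\Lambda^2|V_x|^2=\varrho p^2+\frac{r^2}{\varrho\Lambda^2}. \tag{3}$$

For $1\le R\le4X$, the dissipation $\mu$ satisfies
$$\mathbb E_{\mathbb Q}\int_0^t\!\int_{-R}^R\mu\,1_{\{1/4\le\varrho\le4\}}\le CtR. \tag{4}$$
To see this, note that $\mu=|v_y|^2/\sigma_0^2$. On the indicated set, $A\asymp|v(s,y)|$ and $\lambda\asymp\lambda'(s,y):=(|v(s,y)|\sigma(y))^{2/3}$. Also $dt\,dx=\lambda^{3/2}ds\,dy$, and for fixed $(s,y)$ the point $y_0$ ranges over a length $O(R/\sqrt{\lambda'})$. So the left side of (4) is at most
$$\frac{CR}{\mathcal N}\,\mathbb E\iint\lambda'1_{\{s\le Ct/\lambda'\}}|v|^{P-2}|v_y|^2\,ds\,dy\le CtR\,\frac{\mathcal E}{\mathcal N},$$
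by stationarity. The same argument bounds the mean of the space integral at $t=0$ by $CR$.

Where $V\neq0$, Itô's formula gives
$$\begin{aligned}dp&=\big(p_{xx}+r+(p\varrho_x/\varrho)_x\big)dt+\operatorname{Im}\partial_x(d\zeta/V),\\
dr&=\big(r_{xx}+\mu_x-\partial_x\|c\|^2\big)dt-p\operatorname{Im}(\bar Vd\zeta)+\tfrac{r}{\varrho\Lambda}\operatorname{Re}(\bar Vd\zeta)-\Lambda\operatorname{Re}(\bar Vd\zeta_x).\end{aligned} \tag{5}$$
Let $\mathsf n(t)=V(t,0)/|V(t,0)|$, with $\mathsf n=1$ if $V(t,0)=0$. Let $\varsigma=\Lambda\|c'(0)\|\le C$. The formulas
$$dB=-\operatorname{Im}(\bar{\mathsf n}\,d\zeta(t,0)),\qquad \varsigma\,dZ=-\Lambda\operatorname{Re}(\bar{\mathsf n}\,d\zeta_x(t,0))$$
define independent standard Brownian motions $B$ and $Z$.

### 3.2 The model system

We shall approximate (5) by
$$dp=(p_{xx}+r)\,dt,\qquad dr=(r_{xx}+\mu_x)\,dt+p\,dB+\varsigma\,dZ. \tag{6}$$
Let $H(t,s)\in SL_2(\mathbb R)$ be the fundamental matrix of $dY=Y'dt$, $dY'=Y\,dB$. The propagator of (6) is $H(t,s)e^{(t-s)\Delta}$. If $B$ oscillates by at most $b$ on unit intervals, Gronwall's inequality for $(Y,Y'-BY)$ gives $|H(t,s)|\le e^{C(1+b)(1+t-s)}$.

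Take $\varsigma=0$ and any solution $Y$. Then $U=Yr-Y'p$ satisfies
$$(\partial_t-\Delta)(p/Y)=U/Y^2\quad(Y\ne0),\qquad(\partial_t-\Delta)U=Y\mu_x. \tag{7}$$
Integration by parts gives two identities. First, write $\square=\partial_t+\Delta$. If $\Phi$ decays in $x$ and vanishes for late times, then
$$\iint Y\mu\,\Phi_x=\int(U\Phi-Yp\,\square\Phi)\Big|_{\text{initial time}}-\iint p\,(Y\square^2\Phi+2Y'\square\Phi). \tag{8}$$
Second, if $\vartheta$ vanishes near $t-h$ and equals $1$ on $[t-h/2,t]$, then
$$U(t)=\int_{t-h}^te^{(t-s)\Delta}\big[\vartheta Y\mu_x-(\vartheta''Y+2\vartheta'Y')p\big]ds. \tag{9}$$
The choice $(Y,Y')(t)=(0,-1)$ represents $p(t)$, and $(1,0)$ represents $r(t)$. In the first case $|Y(s)|\lesssim t-s$. The kernel acting on $\mu$ is then bounded, because the heat kernel satisfies $|t\,\partial_xG_t(x)|\le Ce^{-x^2/8t}$.

**Lemma 3.** There are absolute constants $C_1,\lambda_0>0$ with the following property. Let $n\to\infty$, $\Gamma\ge n^{C_1}$ and $|\xi|=1$. With probability tending to one, uniformly in $\xi$, for all $0\le s\le s'\le t\le n$,
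$$|H(t,s')||H(s',s)|\le\Gamma|H(t,s)|,\qquad|H(t,0)\xi|\ge\Gamma^{-1}|H(t,0)|,\qquad|H(n,0)|\ge e^{\lambda_0n}.$$

*Proof.* The angle of $(Y,Y')$ solves $d\theta=-\sin^2\theta\,dt+\cos^2\theta\circ dB$. By Hörmander's theorem its time-one transition density is bounded. The supremum of $|H|$ over a unit interval has all moments. Hence
$$\mathbb Q(|\langle e,H(1,0)\xi\rangle|\le\eta)\le C\sqrt\eta$$
for all unit vectors $e,\xi$.

For matrices $M_1,M_2$, we have $|M_2HM_1|\ge|M_2||M_1||\langle e,H\xi\rangle|$, where $e$ and $\xi$ are singular vectors of $M_2$ and $M_1$. Apply this with $H$ a unit-time block, which is independent of the products on either side. A union bound over $O(n^3)$ integer triples proves the first two assertions. The third is Furstenberg's theorem [8]: i.i.d. $SL_2$ matrices with integrable log-norm, generating a noncompact group with no invariant finite set of lines, have a positive Lyapunov exponent. ∎

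### 3.3 Validity of the model

**Lemma 4.** There is an event $\Omega_0$ with $\mathbb Q(\Omega_0^c)\le X^{-1/2}$ on which the following hold.

(a) For $1\le t\le3T$ and $|x|\le X$, we have $|V-\mathsf n|\le\Lambda^{-1/5}$ and $|S|+\mu\le X^5$. Also, $B$ and $Z$ oscillate by at most $L^{0.6}$ on unit intervals.

(b) Multiply $\mu$ by a cutoff supported in $[-X,X]$ and equal to $1$ for $|x|\le3X/4$. For each integer $k\in[1,2T]$, system (6) has a solution on $[k,k+D^{12}]\times\mathbb R$ that is bounded by $X^6$ and lies within $1/X$ of $S$ for $|x|\le X/2$.

*Proof.* We use a standard consequence of the Burkholder and Kolmogorov inequalities. A stochastic heat convolution with predictable coefficients bounded by $1$ is at most $X^{1/2}$ for $t\le3T$ and $|x|\le\ell^{-C}$, outside an event of probability $O(\ell^k)$ for every $k$. We localize Duhamel formulas in nested boxes whose radii differ by fixed fractions of $X$. Gaussian tails make the cutoff terms smaller than every power of $\ell$.

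*Step 1: the modulus.* By (4), we may assume that the integral in (4) over $[0,3T]\times[-4X,4X]$, and the corresponding integral at time $0$, are at most $X^2$. We may also assume $\|V(0)\|_\infty\le\ell^{-C}$. Then $\varrho(0,x)=1+o(1)$ for $|x|\le4X$.

The function $\sqrt{1+|V|^2}$ is a subsolution of the heat equation, up to a drift $O(\Lambda^{-2}\|c\|^2)$ and noise with coefficients $O(\Lambda^{-1}\|c\|)$. Hence $\varrho\le2$ for $|x|\le3X$. In a smaller box, Duhamel's formula gives $|V_x|\lesssim\Lambda^{1/2}$ for $t\ge1/\Lambda$, and
$$V(t)=e^{(t-t')\Delta}V(t')+O(\Lambda^{-1/2})\qquad(0\le t-t'\le\Lambda^{-3/2}).$$

Each interval of length $\Lambda^{-3/2}$ contains a time $t'$ at which the space integral in (4) is at most $X^2\Lambda^{3/2}$. So, as long as $|V(t,0)|\ge3/4$, the oscillation of $V(t)$ on $|x|\le2X$ is $O(X^{3/2}\Lambda^{-1/4})$. During that time, testing
$$d\varrho=\big(\varrho_{xx}-2\Lambda^{-2}(\mu-\|c\|^2)\big)dt+2\Lambda^{-1}\operatorname{Re}(\bar Vd\zeta)$$
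against a unit bump shows that the local mean of $\varrho$ changes by $O(X^2/\Lambda)$. Thus $|V(t,0)|$ stays near $1$, and $|V-\mathsf n|\le\Lambda^{-1/5}$.

*Step 2: the gradients.* Suppose $1+\sqrt\mu\le M$ in a box. Initially we may take $M=C\Lambda^{3/2}$. Use (9) with $B=0$, with $Y$ affine and with $h=1/X$. The remaining terms $dF_1,dF_2$ of the two equations (5) add
$$\int e^{(t-s)\Delta}\big[\vartheta Y\,dF_2-(\vartheta Y)'dF_1\big].$$
In space-time, $\partial_xG\in L^{4/3}$ for bounded times. Interpolation gives $\|\varrho_x\|_{L^4}\lesssim X^{1/2}\Lambda^{-1/4}$ and $\|\mu\|_{L^4}\le X^{1/2}M^{3/2}$. In a smaller box we obtain
$$|p|\lesssim X^2+X^{-1/2}M,\qquad|r|\lesssim XM+X^{1/2}M^{3/2}.$$
By (3), $M$ improves to $C(X^2+X^{-1/2}M)$. After a bounded number of steps $M\lesssim X^2$, which proves (a).

*Step 3: comparison.* Solve (6) from the cut-off data $S(k)$. By (a), equations (5) and (6) differ by terms whose coefficients are $O(X^5\Lambda^{-1/5})=O(X^{-15})$, one of them in divergence form. On the interval in question, $|H|\le e^{CL^{0.6}D^{12}}=X^{o(1)}$. Variation of constants proves (b). ∎

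In the rest of §3 and in §§4–6, $S$ denotes the solution in (b) on the time interval under discussion. Let $\Omega_1\subset\Omega_0$ be the event that

- $B$ and $Z$ oscillate by at most $D^{2/3}$ on unit intervals, and
- $\int_0^t\int_{-R}^R\mu\le D(tR)^{1.01}$ for all $1\le t\le3T$ and $R\ge1$.

Summing (4) over dyadic $t$ and $R$ gives $\mathbb Q(\Omega_1)\to1$. On $\Omega_1$, apply (9) first to $p$ and then to $r$, including the additional term $\varsigma\int\vartheta Y\,dZ$. This gives
$$|S(t,x)|\le e^{D^{3/4}}(t+|x|)^7\qquad(2\le t\le2T). \tag{10}$$

### 3.4 Direct signal–noise mixing

**Lemma 5.** $\mathbb Q(\varsigma>e^{-D^{10}})\to0$.

*Proof.* For a test function $\chi$, and $e_2=(0,1)$,
$$\int S(t)\chi=H(t,t_0)\!\int S(t_0)e^{(t-t_0)\Delta}\chi+\varsigma\!\int_{t_0}^tH(t,s)e_2\,dZ-\int_{t_0}^tH(t,s)e_2\Big(\int\mu\,e^{(t-s)\Delta}\chi'\Big)ds. \tag{11}$$
Take $t_0=2$, $t=2+D^{11}$, $R=e^{10D^{10}}$ and $\Gamma=R^{0.01}$. Let $\chi$ be a smooth probability density at scale $R$, and put $H=H(t,t_0)$. On $\Omega_1$ and the event of Lemma 3, the last term is at most $R^{-0.9}|H|$.

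Given $B$ and the past at $t_0$, the middle term is Gaussian. By Lemma 3 and Fubini's theorem, with probability tending to one, $|H(t,s)e_2|\ge\Gamma^{-2}|H|$ for half of the $s\in[2,3]$. If $\varsigma>R^{-0.1}$, it follows that $|\int S(t)\chi|\ge R^{-1/2}e^{\lambda_0D^{11}}$ with conditional probability tending to one. This contradicts (10). ∎

We now condition on $\varsigma\le e^{-D^{10}}$, which is known at time $0$. On each interval used in §§4–6 we have $|H|\le e^{D^6}$. The spatially constant term $\varsigma\int H(t,s)e_2\,dZ$ is then negligible on $\Omega_0$, by integration by parts. We subtract it.

Thus $S$ solves (6) **with $\varsigma=0$**. By (3), $\sqrt\mu-|p|$ is negligible for $|x|\le X/2$ and is $O(X^6)$ elsewhere.

## 4. Shielding, control and a Harnack inequality

A *reference solution* $\bar S$ is a bounded solution on $\mathbb R$ of (6) with $\varsigma=0$ and $\mu=\bar p^2$. Call $\tau_0\in[1/L,1]$ a *time unit* for $I=[t_0,t_1]$ if $|I|\le D^4\tau_0$ and $B$ oscillates by at most $1/\tau_0$ on subintervals of length $\tau_0$.

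For $R\ge\rho$, let $\varphi_{R,\rho}$ be $-\operatorname{sgn}(x)e^{-|x|/R}$ smoothed at scale $\rho$, so that
$$\varphi_{R,\rho}'\ge cR^{-1}e^{-|x|/R}-C\rho^{-1}1_{\{|x|\le\rho\}},\qquad|\varphi_{R,\rho}^{(j)}|\lesssim\rho^{-j}e^{-|x|/R}.$$

The next lemma says that a quiet region cannot be invaded quickly. It needs only $\Omega_0$, so it also applies to rare noise paths.

**Lemma 6.** Work on $\Omega_0$. Let $|x_0|\le L^C$, let $\tau_0$ be a time unit for $I$, and assume (10) at $t_0$. Let $\bar S$ be a reference solution with
$$\tau_0^{3/2}|\bar p|+\tau_0^{5/2}|\bar r|\le\tfrac12,$$
such that $S(t_0)-\bar S(t_0)$ is negligible for $|x-x_0|\le D^{22}\sqrt{\tau_0}$. Put $w=D^{20}\sqrt{\tau_0}$.

Then $S-\bar S$ is negligible on $I\times[x_0-w,x_0+w]$, and $\mu\le L^Ce^{2|x-x_0|/w}$ up to time $t_1-\tau_0$. This remains true if, at one intermediate time, $\bar S$ is multiplied by a cutoff equal to $1$ for $|x-x_0|\le3w$.

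*Proof.* Translate so that $t_0=x_0=0$. The scaling
$$(t,x,p,r,\mu,B)\mapsto(t/\tau_0,\ x/\sqrt{\tau_0},\ \tau_0^{3/2}p,\ \tau_0^{5/2}r,\ \tau_0^3\mu,\ \tau_0B)$$
reduces us to $\tau_0=1$. Put $\rho=D^{20}$. Both $|S(0,x)|$ and $|\sqrt\mu-|p||$ are at most $e^{|x|/4\rho}$. Let $t^*$ be the first time at which $\max_{|x|\le\rho}|p|=1$, or the end of $I$ if there is none.

*Step 1: bounds before $t^*$.* Let $I'$ be an interval of small length $h$, at distance at least $h$ from $t^*$. Near $I'$ there is a solution with $1/2\le Y\le2$ and $|Y'|\le C$. Take a cutoff $\vartheta$ for $I'$ with $|\vartheta^{(j)}|\lesssim h^{-j}\sqrt\vartheta$. Identity (8) with $\Phi=\vartheta\rho\varphi_{\rho,\rho}$ gives
$$\iint\vartheta\mu e^{-|x|/\rho}\lesssim\rho^2h^{-1}+\rho h^{-2}\iint\sqrt\vartheta\,|p|e^{-|x|/\rho}.$$
By Cauchy–Schwarz, the left side is $O(\rho^3h^{-3})$.

Next take $\Phi=\vartheta[\chi((x-z)/\sqrt h)-\chi(x/\rho)]$, where $\chi$ increases from $0$ to $1$ on $[-1,1]$. The previous bound controls the right side of (8), and we get
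$$\int_{I'}\int_{|x-z|\le\sqrt h/2}\mu\lesssim\rho^2h^{-5/2}e^{|z|/\rho}.$$
Insert this in (9) with a window of length one, or in Duhamel's formula if $t\le1$, and sum over dyadic values of $t^*-s$. Put $s_0=0$ and $s_j=(t^*-2^{-j})_+$ for $j\ge1$. We obtain
$$|p|+\sqrt\mu\le k_j^3e^{|x|/\rho}\ \text{ on }[s_j,s_{j+1}],\qquad k_j=C\rho^{2/3}2^{5j/6}. \tag{12}$$

*Step 2: a barrier.* For a large constant $K$, define $\rho_0=2\rho$ and
$$\rho_{j+1}=\rho_j-Kk_j(t^*-s_j)-\tfrac1{10}\rho2^{-j/2},\qquad \mathcal B_j=\exp\big(k_j(|x|-\rho_j)+Kk_j^2(t-s_j)\big).$$
Since $5/6<1$ and $\rho^{2/3}D^4\ll\rho$, all $\rho_j$ exceed $\rho$.

Choose a negligible $\delta\ge e^{-\rho}$ that bounds, on $|x|\le2\rho$, both $|\sqrt\mu-|p||$ and the linear evolution of the difference of the data, including any intermediate cutoff. For $|x|\le\rho_{j+1}$ and $t\le t^*$ we have $k_j^5\mathcal B_j\le2^{-j}\delta$. We claim that
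$$|p-\bar p|\le K\delta e^{Kt}+k_j^3\mathcal B_j\qquad(s_j\le t\le s_{j+1},\ |x|\le\rho_j). \tag{13}$$

While (13) holds, we have for all $x$
$$|\mu-\bar p^2|\le C(K\delta e^{Kt}+k_j^6\mathcal B_j), \tag{14}$$
with $C$ independent of $K$. For $|x|\ge\rho_j$ this follows from (12). For $|x|\le\rho_j$, the factor $\sqrt\mu+|\bar p|$ is at most $2$ where the first term in (13) dominates, and at most $Ck_j^3$ elsewhere.

The Duhamel kernel taking $\mu-\bar p^2$ to $p-\bar p$ is bounded by $Ce^{Ct}e^{-x^2/8t}$. Moreover, $\int e^{-x^2/8t+k|x|}dx\le C\sqrt t\,e^{2k^2t}$. So (14) yields
$$|p-\bar p|\le\delta+CK^{-3/2}\Big(K\delta e^{Kt}+\sum_{i\le j}k_i^3\mathcal B_i\Big).$$
For large $K$ this improves (13) by a factor of two, and (13) follows by continuity.

Hence $|p|<3/4$ on $|x|\le\rho$, and $t^*$ is the end of $I$. Duhamel's formula and (14) show that $r-\bar r$ is negligible there too. The bound on $\mu$ is (12). ∎

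From now on $\tau=L^{-1/10}$. A *control* is an adapted Lipschitz function $\hat\kappa$, on an interval of length at most $10\tau$ starting at a stopping time, with $|\hat\kappa|\le D^2/\tau$ and $|\hat\kappa'|\le D^2/\tau^2$. Start $Y$ from $(Y,Y')=(1,\hat\kappa)$. The control *succeeds* if $|Y'/Y-\hat\kappa|\le1$ throughout.

On success, $Y=(1+O(\tau))\exp\int\hat\kappa$. We can thus change $Y$ by any factor in $[L^{-C},L^C]$ in time $\tau/3$.

**Lemma 7.** A control succeeds with conditional probability at least $e^{-\tau^{-4}}$. On success, $\tau D^{-3}$ is a time unit, also for two consecutive controls.

*Proof.* The ratio $\kappa=Y'/Y$ solves $d\kappa=dB-\kappa^2dt$. This gives the second assertion. Change measure so that $B$ has drift $\hat\kappa'+\kappa^2=O(D^4\tau^{-2})$ until failure. Then $\kappa-\hat\kappa$ is Brownian, and success has probability at least $1/2$. Girsanov's theorem and Cauchy–Schwarz give an original probability of at least $\frac14e^{-CD^8\tau^{-3}}$. ∎

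Since $e^{2L^{0.4}}X^{-1/2}=o(1/T)$, we obtain the following principle.

> **(★)** Suppose that an event known at a stopping time, followed by the success of at most two controls, is incompatible with $\Omega_0$. Then that event has probability $o(1/T)$.

**Lemma 8.** Let $[t_0,t]$ be a single point or the span of a successful control. Suppose the hypotheses of Lemma 6 hold there with $\tau_0=\tau D^{-3}$ and no intermediate cutoff. Suppose also that at time $t$
$$|\bar r|+|\bar p|/\tau\le\eta\quad\text{for }|x-x_0|\le D^{20}\sqrt\tau,$$
where $L^{-C}\le\eta\le\tau^{-2}$. Let $|\kappa_0|\le2/\tau$. There is a control on $[t,t+2\tau]$ whose success implies, on $\Omega_0$, that
$$\int_{x_0}^{x_0+z}e^{3\tau\Delta}(r-\kappa_0p)(t)\,dx\le CD\eta\tau^{-1/2}(z^2+\tau)\qquad(|z|\le L^C). \tag{15}$$

*Proof.* Translate so that $t=x_0=0$. Start with slope $\kappa_0$. Let $Y$ decrease, up to bounded factors, from $1$ to $Y_0=D\eta\tau^{5/2}$ on $[0,\tau]$. Take $\hat\kappa=0$ on $[\tau,2\tau]$.

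Cut off $\bar S$ to $|x|\le D^{20}\sqrt\tau$, so that initially $|\bar U|\le2\eta$. While $|\bar U|\le3\eta$, (7) gives $|\bar p|\lesssim\tau\eta/Y$. The nonlinear contribution to $\bar U$ is then $O(\tau^{5/2}\eta^2/Y_0)=O(\eta/D)$. So these bounds persist to time $2\tau$, and $|\bar r|\lesssim D^2\eta/Y_0$. Lemma 6 therefore applies and gives
$$Y\mu\lesssim\tau^2\eta^2/Y_0\qquad(|x|\le D^{18}\sqrt\tau).$$

Put $R=|z|+\sqrt\tau$, and use (8) with
$$\Phi(s)=-\vartheta_1(s)\,e^{(3\tau-s)\Delta}1_{[0,z]}+\vartheta_2(s)\,\varphi_{R,\sqrt\tau}.$$
The indicator is signed if $z<0$. The cutoff $\vartheta_1$ falls from $1$ to $0$ on $[4\tau/3,5\tau/3]$. The cutoff $\vartheta_2$ equals $1$ on that interval, is supported in $(\tau,11\tau/6)$, and satisfies $|\vartheta_2^{(j)}|\lesssim\tau^{-j}\sqrt{\vartheta_2}$.

Then $\square\Phi=0$ before time $\tau$, and the initial term in (8) is minus the left side of (15). Discard the positive Gaussian in $\Phi_x$ centered at $z$. The tail of the negative Gaussian beyond $D^{18}\sqrt\tau$ contributes negligibly, by the bound on $\mu$ in Lemma 6. So the left side of (15) is at most
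$$\frac{C\tau^3\eta^2}{Y_0}+Y_0\iint\Big(C\tau^{-2}\sqrt{\vartheta_2}\,|p|-\frac{c\,\vartheta_2\mu}{R}\Big)e^{-|x|/R}\lesssim\frac{\tau^3\eta^2}{Y_0}+\frac{Y_0R^2}{\tau^3}.$$
This proves (15). ∎

## 5. No visible pattern survives

We fix below a small absolute constant $\gamma>0$ and a large absolute constant $N_0$. Put
$$q=L^\gamma,\qquad R_1=q^{1/(N_0+15)},\qquad R_2=L^{50}.$$

**Proposition 9.** Fix any $N$. With probability tending to one, the following holds for $(R,t_0)=(R_1,5/2)$, and for $R=R_2$ and all half-integers $t_0\in[3,T]$. If $|S(t_0)|\le qR^{-N_0}$ on $[-R^2,R^2]$, then
$$|S|\le L^{-N}\quad\text{on }[t_0+\tfrac12,t_0+\tfrac32]\times[-R/2,R/2].$$

*Proof.* We use the following interpolation fact. If $\|\partial^k\phi\|_\infty\le C_kL^Cq^{ik}$ for all $k\ge1$, then, for every $M$,
$$|\partial^j\phi(x)|\lesssim q^{(i+1)j}\sup_{|x'-x|\le1}|\phi(x')|+L^{-M}. \tag{16}$$
It follows from Taylor's formula of high order at scale $q^{-i-1}$.

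**Step 1: smoothing and choice of a window.** Put $t_1=t_0+q^{-2}$. On $\Omega_1$, apply Lemma 6 with time unit $q^{-2}$ to the reference solution with cut-off data. By parabolic smoothing, $S(t_1)$ is negligibly close on $|x|\le R^2/2$ to a function $S^\sharp$ with $\|\partial^kS^\sharp\|_\infty\le C_kq^{k+1}$.

If $|S^\sharp|\le L^{-N-1}$ on $[-R,R]$, the conclusion follows from Lemma 6 with time unit $1/D$, because $|H|=L^{o(1)}$ over bounded times.

Otherwise, consider the radii $5^jR\le R^2/10$, whose number is comparable to $\log L$. By the pigeonhole principle one of them, $R_*$, satisfies
$$m:=\sup_{|x|\le R_*}|S^\sharp|\ge L^{-N-1},\qquad\sup_{|x|\le5R_*}|S^\sharp|\le Cm.$$
Let $\bar S(t_1)$ be $S^\sharp$ times a cutoff that equals $1$ for $|x|\le3R_*$ and vanishes for $|x|\ge4R_*$. By (16), $\|\partial^k\bar S(t_1)\|_\infty\lesssim mq^{2k}$.

For some $c_0\in\{0,1\}$ and $|x_*|\le R_*$, the function $F=(\bar p+c_0\bar r)(t_1)/m$ satisfies $|F(x_*)|\ge1/3$. Call the pattern *broad* if $|F|\ge1/6$ on an interval of length $R_*^{0.9}$ with endpoint $x_*$, and *peaked* otherwise. We show that both cases have vanishing probability.

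**Step 2: broad patterns grow too much.** Consider the first time $t_1$ with a broad pattern. Write $H_s=H(s,t_1)$. Work on $\Omega_1$ and on the event of Lemma 3 with $n=D^2$ and $\Gamma=R^{0.01}$.

Use (11) from $t_1$ to $t=t_1+n$, with $\chi$ a smooth probability density adapted to the broad interval. Its first term has size at least $cm|H_t|/\Gamma$.

Let $s_*$ be the first time at which $m|H_s|\ge\Gamma^{-3}$. Before $s_*$, a bootstrap gives $|\bar S(s)|\lesssim m|H_s|$, since Lemma 3 bounds the nonlinear Duhamel term by $CD\Gamma^{-2}m|H_s|$. Lemma 6, with time unit $1/D$, then gives $\mu\le m|H_s|$ for $|x|\le5R_*/2$. After $s_*$, Lemma 3 gives $|H(t,s)|\le\Gamma^5m|H_t|$. The total dissipation in the window is at most $R_*^{1.1}$.

The last term of (11) is therefore at most
$$Cm|H_t|\big(D^2\Gamma R_*^{-0.9}+\Gamma^5R_*^{-0.7}\big)=o(m|H_t|/\Gamma).$$
Since $|H_t|\ge e^{\lambda_0D^2}$, this contradicts (10). So the probability that a broad pattern ever occurs tends to zero.

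**Step 3: two moves.** Now suppose the pattern is peaked and (10) holds at $t_1$. We construct controls to which (★) applies.

Put $\varepsilon=m^{2/5}\tau$ and $E=qR_*$. Below, the exponents in $E^C$ and $q^C$ are absolute. Since $m\lesssim qR^{-N_0}$ and $R_*\le R^2$, we can fix $\gamma$ and $N_0$ so that
$$\varepsilon\le\tau^{0.99},\qquad E^C\le\varepsilon^{-0.001},\qquad q^C\le\tau^{-0.001}.$$
Write $\phi=\mathcal O(\alpha)$ if $\|\partial^k\phi\|_\infty\le C_k\alpha E^Cq^{2k}$ for all $k\ge0$.

By (7), the functions $f=\bar p/(mY)$ and $W=\bar U/m$ solve
$$f_t=f_{xx}+Y^{-2}W,\qquad W_t=W_{xx}+mY^3(f^2)_x .$$
Define $Y_*\ge1$ by $\tau Y_*^{-2}=\varepsilon^{1.2}$. Then $\tau mY_*^3=\varepsilon^{0.7}$. A *move* lasts time $\tau$. Its prescribed profile for $Y$ starts and ends at $Y_*$ with zero slope, and has a plateau on the middle third. There are two kinds.

*The move $\mathsf L(b)$, for $\varepsilon\le b\le1$.* Lower $Y$ so that $\int Y^{-2}=b'=(1+O(\tau))b$. If $f$ and $bW$ are $\mathcal O(1)$, the result is
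$$f\leftarrow e^{\tau\Delta}(f+b'W)+\mathcal O(\varepsilon^{0.6}),\qquad W\leftarrow e^{\tau\Delta}W+\mathcal O(\varepsilon^{0.6}).$$

*The move $\mathsf N(b)$, for $1\le b\le\varepsilon^{-0.6}$.* Raise $Y$ so that $\int mY^3=b'=(1+O(\tau))b$. If $f$ and $W/b$ are $\mathcal O(1)$, the result is
$$f\leftarrow e^{\tau\Delta}f+\mathcal O(\varepsilon^{0.6}),\qquad W\leftarrow e^{\tau\Delta}W+b'\big(\partial_xQ[f]+\mathcal O(\varepsilon^{0.6})\big).$$
Here $Q[f]$ is a weighted average over $s\in[0,\tau]$ of $e^{(\tau-s)\Delta}(e^{s\Delta}f)^2$.

To verify these formulas, put $J(s,t)=\int_s^tY^{-2}$ and write
$$f(t)=e^{t\Delta}\big(f(0)+J(0,t)W(0)\big)+\int_0^tJ(s,t)\,mY(s)^3\,\partial_xe^{(t-s)\Delta}f(s)^2\,ds.$$
In both moves, $J(s,t)mY(s)^3\lesssim\varepsilon^{0.6}/\tau$. Put the derivative on the heat kernel. The equation is then a contraction in each norm $\sum_{j\le k}q^{-2j}\|\partial^j\cdot\|_\infty$, because $\varepsilon^{0.6}\tau^{-1/2}E^C\to0$. Thus $f=\mathcal O(1)$. Putting the derivative on $f^2$ now gives the stated errors.

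Throughout the moves, $c\sqrt\tau\le Y\le\varepsilon^{-0.44}Y_*$, and we will have $W=\mathcal O(\varepsilon^{-0.6})$. So $\bar S$ meets the smallness condition of Lemma 6 with $\tau_0=\tau D^{-3}$.

**Step 4: creating a maximum.** First bring $Y$ from $1$, with zero slope, to $Y_*$ in time $\tau$. If $c_0=1$, pass through a low plateau so that $\int Y^{-2}=1+O(\tau)$. The estimate for $\mathsf L$ applies and gives $f=F+o(1)$ and $W=O(1)$.

Next apply $\mathsf N(\varepsilon^{-0.02})$ and $\mathsf L(R_*^2\varepsilon^{0.02})$. Call the resulting first component $g$. Then $g=\mathcal O(1)$, $W=\mathcal O(\varepsilon^{-0.02})$, and uniformly on $\mathbb R$,
$$g=R_*^2\,\partial_x\big(F^2+o(1)\big)+O(1).$$
Because the pattern is peaked, an antiderivative $\psi$ of $g$ has a local maximum $x_0$ within $R_*^{0.9}$ of $x_*$. Moreover, $\psi$ drops by at least $cR_*^2$ within distance $2R_*^{0.9}$ of $x_0$.

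Translate so that $x_0=0$ and $\psi(0)=0$, and put
$$\alpha=\sup_{x\ne0}\frac{|\psi(x)|}{x^2}\in[cR_*^{0.2},E^C],\qquad a_0=-g'(0)\in[0,2\alpha].$$
We have $g(0)=0$ and $|\psi(x)|\lesssim R_*^2+|x|$. By (16),
$$|\partial^j\psi(x)|\lesssim q^{3j}\alpha(1+x^2). \tag{17}$$

**Step 5: making the maximum degenerate.** Write $\Psi(z)=\int_0^ze^{3\tau\Delta}f$. We claim that after at most two more moves there are $\eta_0\in[\tau^{0.03},E^C]$ and $|z|\le R_*$ such that
$$|f|\le\eta_0\sqrt\tau\ \text{ on }|x|\le D^{20}\sqrt\tau,\qquad|\Psi(z)|\ge D^2\eta_0(z^2+\tau)+q^{-C}. \tag{18}$$
Let $\delta=R_1^{-0.1}$.

*Case 1: $a_0\le\delta\alpha$.* Keep $f=g$ and take $\eta_0=2D^{20}\delta\alpha$. The first inequality in (18) follows from (17). The supremum defining $\alpha$ is attained at some $z$ with $cq^{-9}\le|z|\le R_*$. By (17), $|\Psi(z)|\ge\alpha z^2/2$. This proves (18).

*Case 2: $a_0>\delta\alpha$.* Apply $\mathsf N(\varepsilon^{-0.6})$ and $\mathsf L(\varepsilon^{0.6}/(2a_0))$. Then
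$$f=e^{2\tau\Delta}g+\frac{1+O(\tau)}{2a_0}\,\partial_xe^{\tau\Delta}Q[g]+\mathcal O(\varepsilon^{0.58}).$$
For $|x|\le1$, (17) gives
$$f=g\,(1+g'/a_0)+O(q^C\tau\alpha+\varepsilon^{0.57}),\qquad g\,(1+g'/a_0)=O(q^C\alpha x^2).$$
So the first inequality in (18) holds with $\eta_0=\tau^{0.03}\alpha$. For $|z|\le R_*$, (16) and (17) give
$$\Psi(z)=\psi(z)+\frac{g(z)^2}{2a_0}+O\Big(q^C\tau\Big[\alpha(1+z^2)+\frac1{a_0}\sup_{|x-z|\le3}g^2\Big]+\varepsilon^{0.57}\Big). \tag{19}$$

Let $x_1$ be the first positive solution of $g(x)=-a_0x/2$. By (17), $x_1\ge q^{-C}$. Since $a_0\to\infty$ and $|\psi|\lesssim R_*^2$ on $[0,R_*]$, this solution exists and $x_1\le R_*/2$. By its definition,
$$\psi(x_1)+\frac{g(x_1)^2}{2a_0}\le-\frac{a_0x_1^2}4+\frac{a_0x_1^2}8=-\frac{a_0x_1^2}8.$$

Let $x_2$ maximize $g(x)^2e^{-|x-x_1|}$. Then $|x_2-x_1|\lesssim D$. For both $z=x_1$ and $z=x_2$, the supremum in (19) is $O(g(x_2)^2)$.

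- If $g(x_2)^2\le\tau^{-1/2}\alpha^2(1+x_1^2)$, then (19) gives $|\Psi(x_1)|\ge a_0x_1^2/10$.
- Otherwise, (19) gives $\Psi(x_2)\ge\alpha(1+x_2^2)$.

Either way $|\Psi(z)|\ge q^{-C}\alpha(1+z^2)$ at some $|z|\le R_*$, and (18) follows.

**Step 6: contradiction.** At the end of the moves, $\kappa=Y'/Y$ lies in $[-1,1]$ and $\bar r=\kappa\bar p+mW/Y$. For $\kappa_0=\kappa\mp1/\tau$,
$$\bar r-\kappa_0\bar p=\pm\frac{mY}\tau\big(f+O(\varepsilon^{0.59})\big).$$
Choose the sign to be that of $\Psi(z)$. By Lemma 6, $S-\bar S$ is negligible on $|x|\le1.2R_*$. Lemma 8 applies with $\eta=3mY\eta_0/\sqrt\tau$. If its control succeeds, then on $\Omega_0$,
$$|\Psi(z)|\le CD\eta_0(z^2+\tau)+\varepsilon^{0.58}.$$
This contradicts (18).

The moves together form one control, and Lemma 8 supplies a second. By (★), a peaked pattern satisfying (10) has probability $o(1/T)$ at each time. A union bound completes the proof. ∎

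## 6. Flatness spreads

**Proposition 10.** If $N$ is large enough, then with probability tending to one the following holds for all integers $k\in[3,T]$. If $|S|\le L^{-N}$ on $[k,k+1]\times[-1,1]$, then $|S(k+\frac12)|\le R_2^{-N_0}$ on $[-R_2^2,R_2^2]$.

*Proof.* Here the exponents $C$ do not depend on $N$. Take $x_0=0$, $\kappa_0=\pm1/\tau$ and $\eta=2L^{-N}/\tau$. Consider the first time at which (10) holds, $|S|\le L^{-N}$ on $[-1,1]$, and (15) fails by a factor of two. By Lemma 8 and (★), with probability tending to one there is no such time.

Work on this event and on $\Omega_1$. Put $\Theta(t,z)=\int_0^ze^{3\tau\Delta}p$. The two choices of $\kappa_0$ give
$$\Theta_t-\Theta_{zz}=\int_0^ze^{3\tau\Delta}r-\partial_xe^{3\tau\Delta}p(t,0)\le-\frac{|\Theta|}\tau+L^{C-N}$$
for $t\in[k,k+1]$ and $|z|\le3R_2^2$.

For $|z_0|\le2R_2^2$, let $w(z)=\operatorname{sech}(z-z_0)$, $I=\int\Theta w$ and $J=\int|\Theta|w$. Since $|w''|\le w$,
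$$I'\le-\frac J{2\tau}+L^{C-N},\qquad|I|\le J.$$
If $|I|$ exceeded $L^{C-N}$ at a time in $[k+0.1,k+0.9]$, it would grow exponentially at rate at least $1/(4\tau)$: forward in time if $I<0$, and backward if $I>0$. This contradicts (10). Integrating the differential inequality now gives
$$\int_{k+0.1}^{k+0.9}J\,dt\lesssim L^{C-N}.$$

Use (8) on intervals of length $1/D$, where we can take $Y\asymp1$, with
$$\Phi=\vartheta(t)\,e^{3\tau\Delta}\Big(\int_{-\infty}^xw-\pi1_{\{x>0\}}\Big).$$
The negative part of $\Phi_x$ is a Gaussian at the origin, where $\mu$ is small. After integration by parts, the right side of (8) involves only $\int\Theta w^{(j)}$ and derivatives of $e^{3\tau\Delta}p$ at the origin. Hence
$$\int_{k+0.2}^{k+0.8}\!\int\mu w\le L^{C-N}.$$
Formula (9), applied first to $p$ and then to $r$, gives $|S(k+\frac12)|\le L^{C-N/2}$ on $[-R_2^2,R_2^2]$. ∎

By (10), $|S(5/2)|\le R_1^{15}=qR_1^{-N_0}$ on $[-R_1^2,R_1^2]$. Apply Proposition 9 with $R_1$. Then alternate Proposition 10 with Proposition 9 for $R_2$. For every large fixed $N$, we obtain for the original field (3)
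$$\mathbb Q\big(|S|\le2L^{-N}\text{ on }[4,T]\times[-R_2/2,R_2/2]\big)\to1. \tag{20}$$

## 7. The flat state is unstable

We show that (20) is impossible. Again, the exponents $C$ do not depend on $N$.

**A small change of the noise.** A multiple of $\sin(\ell y)(\cos\ell y-\cos\ell y_0)$ has the form $h(x)=x+O(x^2/\Lambda)$ for $|x|\le X$. Since $b_1b_2\ne0$, it is a combination of $c_1$ and $c_2$ with coefficients at most $\ell^{-C}$.

Add $i\delta_0L\,\mathsf n(t)h(x)\,dt$ to $d\zeta$ on $[4,4+1/L]$, where $\delta_0$ is a large fixed power of $\ell$. Let $V'$ be the resulting solution. By Girsanov's theorem, the laws of $V$ and $V'$, jointly with the initial data, are at total variation distance $o(1)$. So with probability tending to one, both solutions satisfy the bounds of (20) and Lemma 4(a).

Put $\omega=\log(V'/V)$ and $\Xi=(\Lambda\operatorname{Im}\omega,-\Lambda^2\operatorname{Re}\omega)$. Stop when one of those bounds fails in the box $|x|\le R_2/2$, or when $\sup|\Xi|=1$ there. Until then,
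$$|\Xi_x|=|(p'-p,\ r'/\varrho'-r/\varrho)|\lesssim L^{-N}. \tag{21}$$

Apart from the added force,
$$d\omega=\Big(\omega_{xx}+\Big(\frac{V_x}V+\frac{V'_x}{V'}\Big)\omega_x-\frac i2\Lambda\varrho\,(e^{2\operatorname{Re}\omega}-1)\Big)dt+\frac{e^{-\omega}-1}{\Lambda V}\,d\zeta .$$
Thus $\Xi$ solves the homogeneous version of (6), up to drift terms linear in $(\Xi,\Xi_x)$ and noise terms linear in $\Xi$. All these terms have adapted coefficients of size $O(L^{-N})$. During the pulse there is also a force $\delta_0L\,(xe_1+O(L^{C-N}))$, where $e_1=(1,0)$.

**Growth of the difference.** Let $\|\cdot\|$ be the $L^2$ norm for the probability density proportional to $e^{-|x|/T}$. The heat semigroup is uniformly bounded in this norm up to time $T$. Let $\chi$ be a cutoff for the box, equal to $1$ for $|x|\le R_2/4$, and put $\Xi_k=\chi\Xi(k)$. The cutoff errors are $O(e^{-L^{40}})$.

Apply the $L^2$ energy inequality and Chebyshev's inequality conditionally on each unit interval. With probability tending to one, up to the stopping time and for all $5\le k<T$,
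$$\begin{aligned}\|\Xi_{k+1}-H(k+1,k)e^{\Delta}\Xi_k\|&\le L^{2-N}\|\Xi_k\|+e^{-L^{39}},\\ \sup_{[k,k+1]}\|\chi\Xi\|&\le L^2\|\Xi_k\|+e^{-L^{39}}.\end{aligned} \tag{22}$$
In the same way, $\sup_{[4,5]}\|\chi\Xi\|\le\delta_0L^C$ and $\|\Xi_5-\delta_0x\xi\|\le\delta_0L^{C-N}$. Here
$$\xi=L\int_4^{4+1/L}H(5,s)e_1\,ds$$
satisfies $L^{-1}\le|\xi|\le L$ with probability tending to one.

Iterate (22), using $e^\Delta x=x$ and Lemma 3 with $\Gamma=T^{C_1}$. The inequality $|H(k,j+1)||H(j,5)|\le\Gamma^2|H(k,5)|$ gives, by induction,
$$\|\Xi_k-\delta_0xH(k,5)\xi\|\le L^{C-N}\delta_0|H(k,5)\xi|. \tag{23}$$

Fix $N$ much larger than all the exponents $C$. By (21), $\Xi_k$ is within $L^{C-N}$ of a constant vector. The function $x$ is orthogonal to constants, so (23) forces
$$\delta_0|H(k,5)\xi|+\|\Xi_k\|\le L^{C-N}.$$
By (21) and (22), $\sup|\Xi|$ cannot then reach $1$ during the next unit interval.

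The induction therefore continues to $k=T$, and $\delta_0|H(T,5)\xi|\le1$ with probability tending to one. But Lemma 3 gives, also with probability tending to one,
$$\delta_0|H(T,5)\xi|\ge e^{-CL}e^{\lambda_0(L^2-5)}\to\infty .$$
This contradiction proves Proposition 2, and hence Theorem 1. ∎
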